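# Semistable Abelian Varieties over $\mathbb{Z}[1/N]$ for $N\le 31$

Claude

*Autonomous unpublished manuscript*

### Abstract

Let $N\le 31$ be squarefree. We prove that every semistable Abelian variety over $\mathbb{Q}$ with good reduction outside $N$ is isogenous to a product of factors of $J_0(N)$. No form of the GRH is assumed. In particular, there is no non-zero such variety for $N=6$ or $N=10$, as Calegari proved under the GRH. It follows that a finite set of primes is the exact set of bad primes of a non-zero semistable Abelian variety over $\mathbb{Q}$ if and only if its product is not one of $1,2,3,5,6,7,10,13,22$.

## 1 Introduction.

Fontaine [9] showed that a non-zero Abelian variety over $\mathbb{Q}$ must have bad reduction somewhere. His proof compares lower bounds for discriminants with an upper bound for the ramification of torsion points. We need the following case of that upper bound, stated in the upper numbering of [22].

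**Theorem 1.1 (Fontaine)** *Let $K$ be the completion of $\mathbb{Q}_2^{unr}$. For $u>1$, the ramification group $\mathrm{Gal}(\overline K/K)^u$ acts trivially on the points of every finite flat commutative group scheme over $\mathcal{O}_K$ killed by $2$.*

To allow semistable reduction at the primes dividing a squarefree integer $N$, one adds the following result [10].

**Theorem 1.2 (Grothendieck)** *If $A$ is semistable at $p$ and $\ell\ne p$, then $(\sigma-1)^2=0$ on the $\ell$-adic Tate module of $A$ for all $\sigma$ in an inertia group at $p$.*

Brumer and Kramer [1] proved that no non-zero semistable Abelian variety over $\mathbb{Z}[1/N]$ exists for $N=2,3,5,7$, and Schoof [19] added $N=13$. Calegari [4] treated $N=6$ and $10$ assuming the GRH. For $N=11,15,23$, Schoof [19, 20, 21] showed that every such variety is isogenous to a power of $J_0(N)$, and in [3] he is credited with $N=17$ and $19$ as well. Campagna and Goodman [6] prove the case $N=19$ and announce $N=29$.

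In this paper we settle all squarefree $N\le31$ unconditionally. The cases $N=14,21,22,26,30,31$ appear to be new even under the GRH. Recent preprints such as [13, 23] announce strong results on the zeros of Dedekind zeta functions, but we use none of them. No machine computation is needed.

The earlier proofs study $A[\ell]$ for a prime $\ell\nmid N$. This leads Calegari to $\ell=5$ for $N=6$, and to $\ell=3$ for $N=10$, where the root discriminants exceed Odlyzko's unconditional constant $4\pi e^\gamma=22.38\ldots$. We take $\ell=2$ *even when $2$ is a bad prime*. Raynaud's decomposition of a semistable $1$-motive [17] shows that this costs only a square root of $2$, so that $\mathbb{Q}(A[2])$ has root discriminant less than $4\sqrt N$ for either parity of $N$. This is below $4\pi e^\gamma$ exactly when $N\le 31$. We prove nothing for larger $N$. Near the end of the range the resulting degree bounds are very weak, and we bound the index of the inertia group instead.

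We do not classify extensions of group schemes. We show that the Tate module has a constituent of dimension at most two, and then apply Serre's modularity conjecture. (The proof of that conjecture uses some of the earlier results above, so we do not claim independent proofs of those.) Several ideas are borrowed. For odd $N$, our admissible fields are the controlled fields of Brumer and Kramer [2], who also generate Galois groups by a complex conjugation and an inertia element. Modules of the form $U+(\sigma-1)U$ occur in [4, Lemma 4.1], and similar ones in [2]. The tangent space computation in section 2.8 is in the spirit of Calegari and Emerton [5].

## 1.1 Notation.

Throughout, $A/\mathbb{Q}$ is semistable with good reduction outside the squarefree integer $N$. Let $T$ be its $2$-adic Tate module and $V=T\otimes\mathbb{Q}_2$. Let $\mathcal{G}=\mathrm{Gal}(\overline{\mathbb{Q}}/\mathbb{Q})$. A *lattice* is a finitely generated $\mathcal{G}$-stable $\mathbb{Z}_2$-submodule of some $V^r$, not necessarily of full rank.

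Fix an embedding $\overline{\mathbb{Q}}\hookrightarrow\overline K$, with $K$ as in Theorem 1.1. Let $\mathcal{I}\subset\mathcal{D}\subset\mathcal{G}$ be the resulting inertia and decomposition groups at $2$. Let $\chi$ be the $2$-adic cyclotomic character and $c$ a complex conjugation. For odd $p$, let $\sigma_p\in\mathcal{G}$ be an element of an inertia group at $p$ which moves $\sqrt p$. We write $\Phi$ for the Frattini subgroup.

A *break* is a jump of the ramification filtration in the upper numbering. Recall that if $E$ is a $2$-adic field with normalized valuation $v$ and $v(2)=e$, then

$$E(\sqrt x)/E\ \text{ has break } 2e \text{ if } v(x) \text{ is odd, and break } 2e-1 \text{ if } v(x-1)=1. \tag{1}$$

Every quadratic extension of $K$ is of one of these two kinds.

# 2 Local Considerations.

## 2.1 Preliminaries.

Let $K_1\subset\overline K$ be the field fixed by $\mathcal{I}^u$ for all $u>1$. By (1), for $x\in K^*$ we have $\sqrt x\in K_1$ exactly when $v(x)$ is even.

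**Definition 2.1** *A finite Galois extension $L/\mathbb{Q}$ is $N$-admissible if:*

1. *it is unramified at odd $p\nmid N$, and has ramification index at most $2$ at odd $p\mid N$;*
2. *$L\subset K_1$ if $N$ is odd, and $L\subset K_1(\sqrt2)$ if $N$ is even.*

Admissibility passes to composita and to Galois subfields. Let $\Omega_N$ be the union of all $N$-admissible fields. Its quadratic subfields are the $\mathbb{Q}(\sqrt d)$ with $d\neq1$ a positive or negative divisor of $N$.

**Lemma 2.1** *Let $\Pi$ be the inertia group at $2$ of an $N$-admissible field.*

*(a) The only possible break of $\Pi$ greater than $1$ is $2$. It can occur only if $N$ is even, and $|\Pi^u|\le2$ for $u>1$.*

*(b) If $\Pi$ is a $2$-group, it is elementary Abelian.*

**Proof.** For $u>1$, the group $\mathcal{I}^u$ fixes $K_1$, and it moves $\sqrt2$ exactly when $u\le2$. This gives (a). Since $\mathrm{Gal}(K_1(\sqrt2)/K)=\mathrm{Gal}(K_1/K)\times\mathbb{Z}/2$, it suffices to prove (b) for a quotient $\Pi$ of $\mathrm{Gal}(K_1/K)$. Every quadratic extension of $K$ has break at least $1$. So $\Pi^1$ surjects onto $\Pi/\Phi(\Pi)$, and $\Pi^1=\Pi$. Thus $\Pi$ has a single break, and is elementary Abelian. $\square$

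We recall Raynaud's uniformization [17]. There is an extension $\tilde A$ of an Abelian scheme over $\mathcal{O}_K$ by a split torus, and a free subgroup $Y\subset\tilde A(K)$, such that $A(\overline K)=\tilde A(\overline K)/Y$ as $\mathcal{I}$-modules. If $A$ has good reduction at $2$, the torus and $Y$ are trivial. Written multiplicatively, each $y\in Y$ has the form

$$y=y_0\cdot\lambda(2),\qquad y_0\in\tilde A(\mathcal{O}_K),\quad \lambda \text{ a cocharacter of the torus}. \tag{2}$$

**Lemma 2.2** *For every lattice $\Lambda$, the field $\mathbb{Q}(\Lambda/2\Lambda)$ is $N$-admissible.*

**Proof.** We may assume $\Lambda\subset T^r$. For large $j$, the module $\Lambda/2\Lambda$ embeds in $\Lambda'/2\Lambda'$, where $\Lambda'=\Lambda+2^jT^r$. Since $\Lambda'$ is the Tate module of a variety isogenous to $A^r$, it suffices to treat $A[2]$.

At odd primes, Theorem 1.2 shows that inertia acts through a group of exponent at most $2$, which is tame and hence cyclic. At $2$, a point of $A[2]$ is represented by a square root $x$ of some $y\in Y$. By (2), $x=x_0\lambda(\sqrt2)$ with $x_0^2=y_0$. Now $x_0$ is a point of a finite flat group scheme over $\mathcal{O}_K$ killed by $2$, namely the $2$-torsion of the $1$-motive $\mathbb{Z}\to\tilde A$, $1\mapsto y_0$. By Theorem 1.1 it is defined over $K_1$. So $x$ is defined over $K_1(\sqrt2)$, and over $K_1$ if the reduction is good. $\square$

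For a lattice $\Lambda$, put
$$W(\Lambda)=\{x\in\Lambda:\ \iota x=\chi(\iota)x\text{ for all }\iota\in\mathcal{I}\}.$$
This submodule is saturated and $\mathcal{D}$-stable, and $\mathcal{I}$ acts trivially on its reduction modulo $2$.

**Lemma 2.3** *If $\mathcal{I}$ acts on $\Lambda/2\Lambda$ through a $2$-group, then $(\mathcal{I}-1)\Lambda\subset W(\Lambda)$ and $\operatorname{rank}\Lambda=2\operatorname{rank}W(\Lambda)$.*

**Proof.** Let $H$ be the identity component of $\tilde A[2^\infty]$, and $H^m$ its maximal multiplicative subgroup. If $x^{2^j}\in Y$ and $\iota\in\mathcal{I}$, then (2) shows that $\iota x/x$ is an integral torsion point of $\tilde A$ with trivial reduction. Hence $(\mathcal{I}-1)V$ lies in the rational Tate module $V(H)$.

The group $\mathcal{I}$ acts on $\Lambda$ through a pro-$2$ group. If $\Lambda\cap V(H)^r$ had non-zero image in $V(H/H^m)^r$, then $H/H^m$ would therefore have an $\mathcal{I}$-fixed point of order $2$. Its closure would be a connected group scheme of order $2$ with connected dual. This is impossible, because the only group schemes of order $2$ over $\mathcal{O}_K$ are $\mathbb{Z}/2$ and $\mu_2$ [15]. So $(\mathcal{I}-1)\Lambda\subset\Lambda\cap V(H^m)^r\subset W(\Lambda)$.

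Let $j=\operatorname{rank}W(\Lambda)$. The character $\det\Lambda$ equals $\chi^j$ on $\mathcal{I}$, and is unramified at odd primes by Theorem 1.2. Hence $\det\Lambda=\chi^j$. By Weil, the Frobenius eigenvalues at a good odd prime $q$ have absolute value $\sqrt q$. Thus $\operatorname{rank}\Lambda=2j$. $\square$

## 2.2 Results.

**Theorem 2.1** *Let $N\le31$ be squarefree. Every semistable Abelian variety over $\mathbb{Q}$ with good reduction outside $N$ is isogenous over $\mathbb{Q}$ to a product of simple factors of $J_0(N)$.*

As $N$ varies, twelve simple varieties occur up to isogeny. They are the elliptic curves of conductors $11$, $14$, $15$, $17$, $19$, $21$, $26$ (two classes) and $30$, and the surfaces $J_0(23)$, $J_0(29)$, $J_0(31)$. The next theorem is a special case, but its proof does not need modularity.

**Theorem 2.2** *There is no non-zero semistable Abelian variety over $\mathbb{Z}[\frac16]$ or over $\mathbb{Z}[\frac1{10}]$.*

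**Corollary 2.1** *Let $N$ be any squarefree positive integer. There is a non-zero semistable Abelian variety over $\mathbb{Q}$ whose bad primes are exactly the primes dividing $N$ if and only if $N\notin\{1,2,3,5,6,7,10,13,22\}$.*

**Proof.** These nine integers are the squarefree $N$ for which $\Gamma_0(N)$ has no newform of weight $2$ [11, 14]. For any other $N$, take the variety attached to a newform. For these nine, Theorem 2.1 leaves only the powers of $J_0(11)$ when $N=22$, and those have good reduction at $2$. $\square$

It suffices to prove Theorem 2.1 for
$$N\in\{14,17,19,21,22,23,26,29,30,31\},$$
since every squarefree integer up to $31$ divides one of these. For such $N$, write $\Omega=\Omega_N$ and $G=\mathrm{Gal}(\Omega/\mathbb{Q})$. Let $I\subset D$ be the images of $\mathcal{I}\subset\mathcal{D}$ in $G$. The images of $c$, and of $\sigma_p$ for odd $p\mid N$, are involutions.

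We define a field $F$ as follows.

- For $N=14,17,21,30$, let $F=\mathbb{Q}$.
- For $N=19,22$, let $k=\mathbb{Q}(\sqrt{-19})$, $\mathbb{Q}(\sqrt{-11})$ respectively, and let $F$ be the ray class field of $k$ of conductor $2$.
- For $N=23,26,29,31$, let $k=\mathbb{Q}(\sqrt{-N})$, and let $F$ be the unramified cyclic cubic extension of $k$.

In the last two cases $F$ is an admissible $S_3$-extension of $\mathbb{Q}$. The following is proved in section 3.

**Theorem 2.3** *The group $G$ is finite, and $P=\mathrm{Gal}(\Omega/F)$ is a $2$-group. Moreover:*

*(a) if $N=19,22,26,29$, then $\mathrm{Gal}(\Omega/k)=P\times\langle\tau\rangle$ with $\tau$ of order $3$;*

*(b) if $N=23,31$, then $I=P$ and $D=\mathrm{Gal}(\Omega/k)$.*

In the rest of section 2 we deduce Theorems 2.1 and 2.2 from it.

## 2.3 $N=6$ and $N=10$.

**Lemma 2.4** *Let $N=2p$, with $p\equiv\pm3\bmod8$ prime. If $\mathcal{G}$ acts on $\Lambda/2\Lambda$ through a $2$-group, then the lattice $\Lambda$ is zero.*

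**Proof.** The image of $\mathcal{G}$ in $\mathrm{Aut}(\Lambda)$ is a pro-$2$ group. Its Frattini quotient is a quotient of $\mathrm{Gal}(\mathbb{Q}(\sqrt{-1},\sqrt2,\sqrt p)/\mathbb{Q})$. Since $-1,2,p$ are independent modulo squares in $\mathbb{Q}_2^*$, the groups $\mathcal{D}$ and $\mathcal{G}$ have the same image in $\mathrm{Aut}(\Lambda)$. Hence $W(\Lambda)$ is itself a lattice, and $W(W(\Lambda))=W(\Lambda)$. Lemma 2.3 gives first $W(\Lambda)=0$ and then $\Lambda=0$. $\square$

If $N=6$ or $10$, then $\mathbb{Q}(A[2])\subset\Omega_{30}$, which is a $2$-extension of $\mathbb{Q}$ by Theorem 2.3. So $T=0$. This proves Theorem 2.2.

## 2.4 Reduction to Dimension Two.

From now on we assume, as we may, that $A$ is simple over $\mathbb{Q}$ of dimension $g>0$.

**Lemma 2.5** *If $V\otimes\overline{\mathbb{Q}}_2$ has an irreducible constituent of dimension at most $2$, then $A$ is isogenous to a factor of $J_0(N)$.*

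**Proof.** Let the division algebra $\mathrm{End}_{\mathbb{Q}}(A)\otimes\mathbb{Q}$ have dimension $d^2$ over its centre, and let the centre have degree $z$. By Faltings [8], $V$ is semisimple with commutant $\mathrm{End}_{\mathbb{Q}}(A)\otimes\mathbb{Q}_2$. Also $V$ is free over the centre tensored with $\mathbb{Q}_2$. So every irreducible constituent of $V\otimes\overline{\mathbb{Q}}_2$ has dimension $2g/zd$. The division algebra acts on $\mathrm{Lie}(A)$, so $zd^2\le g$. The hypothesis therefore forces $d=1$ and $z=g$. That is, $A$ is of $\mathrm{GL}_2$-type.

By Ribet [18, Theorem 4.4] and Khare–Wintenberger [12], a simple variety of $\mathrm{GL}_2$-type over $\mathbb{Q}$ is isogenous to the variety attached to a newform $f$ of weight $2$. The level of $f$ is the conductor of its Galois representations [7]. By Theorem 1.2, this level divides $N$, and the character of $f$ is unramified at every prime, hence trivial. $\square$

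Let $R\subset\mathrm{End}(T)$ be the $\mathbb{Z}_2$-algebra generated by $\mathcal{G}$. It is a lattice under left multiplication. By Lemma 2.2, $\overline R=R/2R$ is a quotient of $\mathbb{F}_2[G]$.

**Lemma 2.6** *If $c$ and some $\sigma_p$ generate the image of $G$ in $\overline R^{\,*}$, then Lemma 2.5 applies.*

**Proof.** By Nakayama's lemma, $R$ is generated by $c$ and $\nu=\sigma_p-1$. Since $c^2=1$ and $\nu^2=0$, the element $c\nu+\nu c$ is central. It acts as a scalar on an irreducible constituent of $V\otimes\overline{\mathbb{Q}}_2$. Choose $x\neq0$ in that constituent with $\nu x=0$. Then the span of $x$ and $cx$ is stable under $c$ and $\nu$. $\square$

## 2.5 $N=17,19,22,26,29$.

Let $p$ be the odd prime dividing $N$, and put $\sigma=\sigma_p$. If $N\ne17$, both $c$ and $\sigma$ map to transpositions in $\mathrm{Gal}(F/\mathbb{Q})$. We conjugate $\sigma$ so that these transpositions differ. The subgroup $\langle\tau\rangle$ is the normal Sylow $3$-subgroup of $G$, so it then lies in $\langle c,\sigma\rangle$.

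**$N=17,19,29$.** The maximal $2$-quotient of $G$ has Frattini quotient $\mathrm{Gal}(\mathbb{Q}(\sqrt{-1},\sqrt p)/\mathbb{Q})$, which is generated by $c$ and $\sigma$. Hence $G=\langle c,\sigma\rangle$, and Lemma 2.6 applies. Since $F\subset\Omega_{11}\subset\Omega_{22}$, the same argument shows that $c$ and $\sigma_{11}$ generate $\mathrm{Gal}(\Omega_{11}/\mathbb{Q})$.

**$N=22,26$.** The element $1+\tau+\tau^2$ is a central idempotent of $\overline R$. Lift it to an idempotent $\mathbf e\in R$. The summands $\mathbf eR(1-\mathbf e)$ and $(1-\mathbf e)R\mathbf e$ vanish modulo $2$, so they vanish, and $\mathbf e$ is central. Thus $\mathbf eT$ is a lattice, and $\tau$ acts trivially on its reduction. Lemma 2.4 gives $\mathbf e=0$. Consequently

$$\tau\text{ has no non-zero fixed vector in any }\overline R\text{-module}. \tag{3}$$

Suppose $N=22$. The prime $2$ has ramification index $3$ in $F$, so $\tau\in I$. The $2$-torsion of the torus in $\tilde A$ is fixed by $I$, so by (3) the torus is trivial. Thus $A$ has good reduction at $2$. Then $G$ acts on $\overline R$ through $\mathrm{Gal}(\Omega_{11}/\mathbb{Q})$, and Lemma 2.6 applies.

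Suppose $N=26$. Now $I$ is a $2$-group. Choose $\iota\in I$ moving both $\sqrt{-1}$ and $\sqrt2$. It fixes $\sqrt{-26}$, so it lies in $P$ and commutes with $\tau$. Therefore $X=(\iota-1)\overline R$ is $\tau$-stable. By Lemma 2.3 applied to the lattice $R$, the group $I$ acts trivially on $X$. Some element of $I$ is non-trivial on $k$, and so conjugates $\tau$ to $\tau^{-1}$. It follows that $\tau$ acts trivially on $X$. By (3), $X=0$, so $\iota=1$ in $\overline R$.

Finally, $c,\sigma,\iota$ generate $\mathrm{Gal}(\mathbb{Q}(\sqrt{-1},\sqrt2,\sqrt{13})/\mathbb{Q})$, and hence they generate $G$. Lemma 2.6 applies once more.

## 2.6 Construction of a Matrix Algebra.

There remain $N=14,21,23,30,31$. In these cases $I$ is a $2$-group. Put $\sigma=\sigma_p$ and $\nu=\sigma-1$, with $p=7,7,23,3,31$ respectively.

For $N=14,21,30$, the group $G$ is a $2$-group, so generation can be checked on quadratic subfields. Exactly one quadratic subfield of $\Omega$ is split at $2$, namely $\mathbb{Q}(\sqrt{-7})$, $\mathbb{Q}(\sqrt{-7})$, $\mathbb{Q}(\sqrt{-15})$ respectively. Let $\psi:G\to\mathbb{F}_2$ be its character. Put $s=c$ for $N=14,21$, and $s=\sigma_5$ for $N=30$. Then

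$$\ker\psi=D\,\Phi(G),\qquad \psi(\sigma)=\psi(s)=\psi(c)=1,\qquad G=\langle I,\sigma,s\rangle. \tag{4}$$

**Lemma 2.7** *Let $X$ be a finite $\mathbb{F}_2[G]$-module generated by a $D$-stable subspace $U$. Suppose that $I$ acts trivially on $U$ and on $X/U$. Then $X=U+\nu U$. If $N=23$ or $31$, then $I$ acts trivially on $X$.*

**Proof.** If $N=23$ or $31$, then $G=D\cup\sigma D$, so $X=U+\sigma U$. Since $I$ is normal, $X^I$ is a submodule containing $U$, and so equals $X$.

In the other cases, let $J$ be the augmentation ideal of $\mathbb{F}_2[G]$, which is nilpotent. Put $X_j=J^jX$ and $U_j=U\cap X_j$ for $j\geq0$, and $U_{-1}=0$. It suffices to prove by induction that
$$X_j=U_j+\nu U_{j-1}+X_{j+1}.$$
For $j=0$ this holds because $U$ generates $X$. Assume it for $j$. By (4), $X_{j+1}$ is the sum of the spaces $yX_j$, where $y$ is $\nu$, $s-1$, or $\iota-1$ with $\iota\in I$. Clearly $(\iota-1)X_j\subset U_{j+1}$.

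Let $y=\nu$ or $s-1$. Then $y^2=0$. By (4) and the isomorphism $G/\Phi(G)\simeq J/J^2$, we have $y\equiv\nu+(\delta-1)\bmod J^2$ for some $\delta\in D$. Since $(\delta-1)U_i\subset U_{i+1}$ for all $i$,
$$yU_j\subset\nu U_j+U_{j+1}+X_{j+2},$$
$$y\nu U_{j-1}\subset y(y+\delta-1)U_{j-1}+X_{j+2}\subset yU_j+X_{j+2}.$$
Hence $yX_j\subset U_{j+1}+\nu U_j+X_{j+2}$, which completes the induction. $\square$

Let $W=W(T)$. By Lemma 2.3, the lattice generated by $W$ has finite index in $T$. After an isogeny we may assume that it equals $T$. Lemma 2.7 applied to $T/2T$, together with Nakayama's lemma, gives $T=W+\nu W$. Comparing ranks, the map $(w,w')\mapsto w+\nu w'$ is an isomorphism $W\oplus W\to T$.

The action of $\mathcal{G}$ is now given by $2\times2$ matrices $\rho(x)$ with entries in $\mathrm{End}(W)$. The group $\mathcal{D}$ acts by upper triangular matrices. Since $\nu^2=0$, for $\iota\in\mathcal{I}$ we have

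$$\rho(\sigma)=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad \rho(\iota)=\begin{pmatrix}\chi(\iota)&*\\0&1\end{pmatrix}. \tag{5}$$

Let $S\subset\mathrm{End}(W)$ be the $\mathbb{Z}_2$-algebra generated by the entries of all the $\rho(x)$, and let $\overline S=S/2S$. The module of column vectors $S^2$ is a lattice, because it embeds in $\mathrm{End}(W)^2\simeq T^g$. By Lemma 2.2, $\rho$ induces a homomorphism $\bar\rho:G\to\mathrm{GL}_2(\overline S)$.

We shall show that *$\overline S$ is generated by one element*. By Nakayama's lemma the same is then true of $S$. So $S$ has a common eigenvector in $W\otimes\overline{\mathbb{Q}}_2$, which gives a two-dimensional subrepresentation of $V\otimes\overline{\mathbb{Q}}_2$. Lemma 2.5 then finishes the proof.

## 2.7 $N=23$ and $N=31$.

By (5), Lemma 2.7 applies to $X=\overline S^2$ and $U=\overline S\oplus0$. Hence $\bar\rho$ factors through $G/I\simeq S_3$. This group is generated by $\sigma$ and an element $\tau\in D/I$ of order $3$. Write
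$$\bar\rho(\tau)=\begin{pmatrix}\alpha&\beta\\0&\delta\end{pmatrix},\qquad\text{so that}\qquad \bar\rho(\sigma\tau)=\begin{pmatrix}\alpha&\beta\\\alpha&\beta+\delta\end{pmatrix}.$$
Here $\alpha^3=1$. The first column of the relation $\bar\rho(\sigma\tau)^2=1$ reads $(\alpha+\beta)\alpha=1$ and $(\alpha+\beta+\delta)\alpha=0$. Thus $\beta=\alpha+\alpha^2$ and $\delta=\alpha^2$. So $\overline S=\mathbb{F}_2[\alpha]$.

## 2.8 $N=14,21,30$.

**Lemma 2.8** *The ring $\overline S$ is local with residue field $\mathbb{F}_2$, and the residual representation is $\left(\begin{smallmatrix}1&0\\\psi&1\end{smallmatrix}\right)$.*

**Proof.** Let $Z$ be a simple $\overline S$-module. As $G$ is a $2$-group, $Z^2$ has a $G$-submodule $X$ of codimension one. Write $X\cap(Z\oplus0)=Z'\oplus0$. Since $Z\oplus0$ generates $Z^2$, the subspace $Z'$ has codimension one in $Z$.

The subspace $Z'\oplus0$ is $D$-stable, is fixed by $I$, and contains $(I-1)X$. By Lemma 2.7, the $G$-module it generates is $Z'\oplus Z'$. Hence $Z'$ is stable under all matrix entries. So $Z'=0$ and $Z=\mathbb{F}_2$.

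The image of $G$ in $\mathrm{Aut}(Z^2)=\mathrm{GL}_2(\mathbb{F}_2)$ is a $2$-group containing $\bar\rho(\sigma)$, so it is lower triangular. Its lower left entry is a non-trivial character vanishing on $D$, and so equals $\psi$. This determines the action of $\overline S$ on $Z$. Thus $\overline S$ has only one simple module. $\square$

Let $\mathfrak m$ be the maximal ideal of $\overline S$. It remains to show that $\dim\mathfrak m/\mathfrak m^2\le1$. A linear form on $\mathfrak m/\mathfrak m^2$ is a homomorphism $\overline S\to\mathbb{F}_2[\epsilon]/(\epsilon^2)$. It is determined by the resulting representation of $G$, which we write as
$$\begin{pmatrix}1+\epsilon a&\epsilon b\\\psi+\epsilon b'&1+\epsilon a'\end{pmatrix}.$$
The functions $a,a',b,b':G\to\mathbb{F}_2$ depend linearly on the form. All four vanish at $\sigma$. The functions $a,a'$ vanish on $I$, and $b'$ vanishes on $D$. Multiplying matrices, we find that $b$ is a character and that
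$$a(xy)=a(x)+a(y)+b(x)\psi(y),\qquad a'(xy)=a'(x)+a'(y)+\psi(x)b(y),$$
$$b'(xy)=b'(x)+b'(y)+\psi(x)a(y)+a'(x)\psi(y).$$
These formulas have three consequences.

1. If $x^2=1$ and $\psi(x)=1$, then $b(x)=0$ and $a(x)=a'(x)$. This applies to $x=c$ and $x=s$.
2. If $x$ commutes with $\sigma$, then $b(x)=0$. This applies to the whole decomposition group at $p$, in which the inertia group $\langle\sigma\rangle$ is normal of order $2$.
3. If $b=0$ and $a(s)=0$, then the form is zero. Indeed, $a$ and $a'$ are then characters vanishing on $I$, $\sigma$ and $s$, so they are zero by (4). Then $b'$ is a character vanishing on $D$ and $\sigma$, so it is zero too.

By the first two statements, a non-zero $b$ is the character of a real quadratic subfield of $\Omega$ which is split at $p$. When $N=30$, this field is also unramified at $5$.

For $N=21$ the only candidate is $\mathbb{Q}(\sqrt3)$, in which $7$ is inert. For $N=30$ it is $\mathbb{Q}(\sqrt2)$, in which $3$ is inert. So in both cases $b=0$, and the form is determined by $a(s)$.

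For $N=14$ the only candidate is $\mathbb{Q}(\sqrt2)$. Here $G=\langle I,\sigma\rangle$, so $b=0$ implies $a=0$. Thus the form is determined by $b$, which has at most two possible values.

In each case $\dim\mathfrak m/\mathfrak m^2\le1$. This proves Theorem 2.1, subject to Theorem 2.3.

# 3 Admissible Fields.

## 3.1 The Index of Inertia.

We use Poitou's form [16] of Odlyzko's unconditional bound. The root discriminant $\delta_L$ of a totally complex field $L$ of degree $n$ satisfies

$$\log\delta_L\ge\gamma+\log4\pi-6.861\,n^{-2/3}. \tag{6}$$

Let $L$ be $N$-admissible of degree $n$. Let $e$ and $w$ be the orders of its inertia group $\Pi$ and its wild inertia group at $2$. Put
$$h(L)=\frac nw,\qquad m(L)=\frac ne+\frac nw,\qquad\Delta_N=\log\frac{\pi e^\gamma}{\sqrt N},$$
where $e^\gamma$ denotes the exponential of Euler's constant. Note that $\Delta_N>0$ for $N\le31$.

**Lemma 3.1** *If $L$ is also totally complex, then*

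$$\Delta_N+\frac{m(L)\log2}{n}\le6.861\,n^{-2/3}. \tag{7}$$

*In particular $n$ is bounded, and $m(L)^2<99.6/\Delta_N$.*

**Proof.** With $v(2)=1$, the different at $2$ has valuation $\int_{-1}^\infty(1-|\Pi^u|^{-1})\,du$. By Lemma 2.1(a) this is at most $2-1/e-1/w$ if $N$ is odd, and at most $\frac12$ more if $N$ is even. Each odd $p\mid N$ contributes at most $\sqrt p$ to $\delta_L$. In either case,
$$\delta_L\le4\sqrt N\cdot2^{-1/e-1/w}.$$
Now (7) follows from (6). The maximum of $\alpha x^2-\beta x^3$ for $x>0$ is $4\alpha^3/27\beta^2$. Taking $x=n^{-1/3}$, $\alpha=6.861$ and $\beta=m(L)\log2$ gives the last assertion. $\square$

Since $\mathbb{Q}(\sqrt{-1})$ is admissible, $G$ is finite. Let $M$ be the maximal $2$-extension of $F$ in $\Omega$. It is totally complex and Galois over $\mathbb{Q}$. The following table gives the bound of Lemma 3.1, and a lower bound for $h(M)$.

| $N$ | 14 | 17 | 19 | 21 | 22 | 23 | 26 | 29 | 30 | 31 |
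|---|---|---|---|---|---|---|---|---|---|---|
| $\Delta_N>$ | .402 | .305 | .249 | .199 | .176 | .154 | .092 | .038 | .021 | .0049 |
| $m(L)\le$ | 15 | 18 | 20 | 22 | 23 | 25 | 32 | 51 | 68 | 142 |
| $h(M)\ge$ | 2 | 2 | 6 | 4 | 6 | 6 | 6 | 6 | 8 | 6 |

To check the last row, note that $h(L)$ divides $h(M)$ for each Galois subfield $L\subset M$.

- For $N=14,17,21$, take $L=\mathbb{Q}(\sqrt{-7})$, $\mathbb{Q}(\sqrt{17})$, $\mathbb{Q}(\sqrt{-3},\sqrt{-7})$ respectively.
- For $N=19,22,23,31$, take $L=F$.
- For $N=26,29$, take $L=F(\sqrt{13})$, $F(\sqrt{29})$ respectively.
- For $N=30$, start with $L_0=\mathbb{Q}(\sqrt{-3},\sqrt5)$. It has two primes above $2$, each with completion $\mathbb{Q}_2(\sqrt5)$. The group $\mathcal{O}_{L_0}[\frac12]^*$ has rank $3$, so adjoining the square roots of its elements gives an admissible field $L$ of degree $4\cdot16=64$. The field $\mathbb{Q}_2(\sqrt5)$ has $16$ square classes, one of which gives the unramified quadratic extension. Hence $w\le8$ and $h(L)\ge8$.

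## 3.2 The Field $M$ for $N=23$ and $N=31$.

**Lemma 3.2** *For $N=23,31$, we have $[M:F]=8$. The inertia and decomposition groups at $2$ in $\mathrm{Gal}(M/\mathbb{Q})$ are $\mathrm{Gal}(M/F)$ and $\mathrm{Gal}(M/k)$.*

**Proof.** The prime $2$ splits in $k$ into non-principal primes. So $F$ has two primes above $2$, both unramified of degree $3$. The class number of $F$ is odd: an unramified quadratic extension would have degree $12$ and root discriminant $\sqrt N<5.6$, whereas (6) gives more than $6$.

If $F(\sqrt x)\subset M$, then $x$ has even valuation at every prime, by admissibility. So $x$ is a unit times a square. Conversely, the field generated over $F$ by the square roots of all units is admissible. Thus the Frattini quotient of $\mathrm{Gal}(M/F)$ is dual to $\mathcal{O}_F^*/\mathcal{O}_F^{*2}$.

The field $F$ has unit rank $2$, and $k$ has unit rank $0$. Hence $\mathcal{O}_F^*/\mathcal{O}_F^{*2}=\langle-1\rangle\oplus E$ as an $S_3$-module, where $E$ is two-dimensional and irreducible under $\mathrm{Gal}(F/k)$.

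Fix a prime $v\mid2$ of $F$. The classes $x$ for which $F(\sqrt x)/F$ is unramified at $v$ form a $\mathrm{Gal}(F/k)$-submodule. It does not contain $-1$. If it contained $E$, then by conjugation the classes in $E$ would give extensions unramified at both primes above $2$, contrary to the class number being odd. So this submodule is zero.

The inertia group at $v$ therefore surjects onto the Frattini quotient, and equals $\mathrm{Gal}(M/F)$. By Lemma 2.1(b) it is elementary Abelian, so it has order $8$. $\square$

## 3.3 Proof that $\Omega=M$.

Suppose $\Omega\neq M$. Let $M'\subset\Omega$ be minimal among the Galois extensions of $\mathbb{Q}$ strictly containing $M$. Then $\Gamma=\mathrm{Gal}(M'/M)$ is a minimal normal subgroup of $\mathrm{Gal}(M'/\mathbb{Q})$, and it is not a $2$-group. Let $o$ be the odd part of $|\Gamma|$.

**Lemma 3.3** *$\Gamma$ has prime order.*

**Proof.** Suppose not. Either $\Gamma$ is elementary Abelian of odd order $o\ge9$, or it is non-solvable. In the second case $o$ has two distinct prime factors by Burnside's theorem, so $o\ge15$. Hence
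$$m(M')>h(M')\ge o\cdot h(M)\ge9\,h(M).$$
This contradicts the table unless $N=31$.

Let $N=31$. Let $t$ be the tame ramification index of $2$ in $M'$, and let $j$ be the index in $\Gamma$ of its intersection with the inertia group. By Lemma 3.2,
$$m(M')=6j(t+1)\le142,$$
and the odd part of $jt$ is $o$. If $j$ is even, then $\Gamma$ is non-solvable and $jt\ge30$, which is impossible.

So $j$ is odd, $jt=o$, and $o+j\le23$. In particular $o\in\{9,15,21\}$. The residue degree $f$ of $2$ in $M'$ divides $3j$, so it is odd. As $t$ divides $2^f-1$, it is prime to $15$. If $o=21$ then $j\ge3$, and if $o=15$ then $j=15$. Both violate $o+j\le23$.

If $o=9$ then $t=1$, and $M'$ has $n=432$ and $e=w=8$. The left side of (7) is then greater than $0.17$, while the right side is less than $0.13$. $\square$

So $\Gamma$ has odd prime order $q$. An Abelian admissible field is multiquadratic. Indeed, its Galois group is generated by the inertia groups, and the one at $2$ is a quotient of $\mathbb{Z}_2^*$, to which Lemma 2.1(b) applies. The action of $\mathrm{Gal}(M'/\mathbb{Q})$ on $\Gamma$ factors through a cyclic group. So the centralizer of $\Gamma$ is $\mathrm{Gal}(M'/k')$ for a field $k'$ of degree at most $2$.

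The Sylow $q$-subgroups of $\mathrm{Gal}(M'/k')$ have order $q$ or $9$, and so are Abelian. By the transfer, the central subgroup $\Gamma$ injects into $\mathrm{Gal}(M'/k')^{ab}$. Thus $k'$ has an Abelian extension of $q$-power degree which lies in $M'$ but not in $M$.

This extension is unramified at odd primes, by admissibility, and it is tame at $2$. It therefore lies in the odd part of the ray class field of $k'$ of conductor $2$. By section 4.1, that odd part is $k'$ itself, unless $k'=k$, in which case it is $F$. In both cases it lies in $M$, a contradiction.

Hence $\Omega=M$. Together with Lemma 3.2, this proves all of Theorem 2.3 except part (a).

## 3.4 Quartic Extensions.

Let $N\in\{19,22,26,29\}$, and let $\tau\in G$ have order $3$. We must show that $\tau$ centralizes $P$. It suffices to show that it acts trivially on $P/\Phi(P)$.

Suppose it does not. The two-dimensional irreducible $\mathbb{F}_2[S_3]$-module is projective and injective, so it is a quotient of $P/\Phi(P)$. Thus $\Omega$ contains an $S_4$-extension $L$ of $\mathbb{Q}$ with $F\subset L$. Let $C$ be a cubic subfield of $F$. By the classical description of quartic fields, $L$ is the Galois closure of $C(\sqrt\alpha)$ for a non-square $\alpha\in C^*$ whose norm to $\mathbb{Q}$ is a square.

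The extension $L/F$ is unramified at odd primes. The only odd prime of $C$ ramified in $F$ is $\mathfrak l$, where $p=\mathfrak l\mathfrak l'^2$ is the odd prime dividing $N$. So $\alpha$ has even valuation at every odd prime other than $\mathfrak l$. The norm condition gives the same at $\mathfrak l$.

For $N=19,22$ we have $2=\mathfrak q^3$ in $C$. For $N=26,29$ we have $2=\mathfrak p\mathfrak q^2$, with $C_{\mathfrak q}=\mathbb{Q}_2(\sqrt{-N})$. Let $\varphi$ be the Herbrand function of $C_{\mathfrak q}/\mathbb{Q}_2$. For $u\ge2$,
$$\varphi(u)=\frac u3\quad(N=19,22),\qquad\varphi(u)=1+\frac u2\quad(N=26),\qquad\varphi(u)=\frac{1+u}2\quad(N=29).$$
If $C_{\mathfrak q}(\sqrt\alpha)/C_{\mathfrak q}$ has break $u$, then $\varphi(u)$ is a break of $L$ at $2$.

For $N=19,22$, the norm condition shows that $v_{\mathfrak q}(\alpha)$ is even. For $N=26,29$, an odd value would by (1) give the break $\varphi(4)=3$ or $5/2$, contrary to Lemma 2.1(a). So $v_{\mathfrak q}(\alpha)$ is even, and by the norm condition so is $v_{\mathfrak p}(\alpha)$.

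Since $C$ has class number one, we may now take $\alpha$ to be a unit of norm $1$. These units form an infinite cyclic group. Section 4.2 exhibits one of them, $\eta$, with $v_{\mathfrak q}(\eta-1)=1$. Such a unit is not a square, so we may take $\alpha=\eta$. By (1), $L$ then has the break
$$\varphi(5)=\tfrac53\quad(N=19,22),\qquad\varphi(3)=\tfrac52\quad(N=26),\qquad\varphi(3)=2\quad(N=29).$$
Each of these contradicts Lemma 2.1(a), the last because $29$ is odd. This completes the proof of Theorem 2.3, and with it the proofs of Theorems 2.1 and 2.2. $\square$

# 4 Appendix.

## 4.1 Quadratic Fields.

Let $d$ be a positive or negative divisor of one of our ten values of $N$. By the standard tables, the odd part of the class number of $\mathbb{Q}(\sqrt d)$ is $3$ for $d=-23,-26,-29,-31$, and is $1$ otherwise.

The group $(\mathcal{O}/2)^*$ has non-trivial odd part only when $d\equiv5\bmod8$, and it is then $\mathbb{F}_4^*$. For $d=-3,5,13,21,29$, it is generated by the respective units
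$$\tfrac{1+\sqrt{-3}}2,\quad\tfrac{1+\sqrt5}2,\quad\tfrac{3+\sqrt{13}}2,\quad\tfrac{5+\sqrt{21}}2,\quad\tfrac{5+\sqrt{29}}2.$$
For the remaining values $d=-11,-19$, the only units are $\pm1$.

So the odd part of the ray class group of conductor $2$ has order $3$ for $d=-11,-19,-23,-26,-29,-31$, and is trivial for all other $d$.

## 4.2 Cubic Fields.

In each row, $C=\mathbb{Q}(\theta)$ has ring of integers $\mathbb{Z}[\theta]$.

| $N$ | polynomial of $\theta$ | discriminant | $\mathfrak p$ | $\mathfrak q$ | $\eta$ |
|---|---|---|---|---|---|
| 19 | $x^3-2x-2$ | $-76$ | | $(\theta)$ | $\theta+1$ |
| 22 | $x^3-x^2-x-1$ | $-44$ | | $(\theta-1)$ | $\theta$ |
| 26 | $x^3-x-2$ | $-104$ | $(\theta)$ | $(\theta+1)$ | $\theta^2+\theta+1=\frac{\theta+1}{\theta-1}$ |
| 29 | $x^3-x^2-2$ | $-116$ | $(\theta-1)$ | $(\theta)$ | $\theta^2+\theta+1=\frac{\theta}{2-\theta}$ |

Minkowski's bound is less than $3$ in the first three rows. In the last row it is less than $4$, and $3$ is inert. The primes above $2$ are principal, so each field has class number one.
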